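# Partial regularity of Faddeev and Skyrme minimizers, and solitons of charge two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Auckly and Kapitanski proved that the Faddeev energy has a Sobolev minimizer in every homotopy class of maps from a closed 3-manifold to $S^2$, and asked whether minimizers are smooth. We prove that every minimizer is smooth on an open set of full measure and continuous outside a set of Hausdorff dimension at most one. The same holds for local minimizers with any compact target, including the Skyrme model. As an application, on $\mathbb R^3$ both models have minimizers of charge $\pm2$, and the Skyrme model has minimizers of infinitely many degrees.

## 1. Introduction

Let $M$ be a smooth Riemannian 3-manifold and $N\subset\mathbb R^m$ a smooth compact submanifold without boundary. For $u\in W^{1,2}_{\rm loc}(M,N)$ set
$$E(u;A)=\int_A e(u),\qquad e(u)=|du|^2+|\Lambda^2du|^2 .$$
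Here $\Lambda^2\xi$ is the array of $2\times2$ minors of $\xi$, so that $|\Lambda^2\xi|^2=\sum_{a<b}|\xi e_a\wedge\xi e_b|^2$. This is the Faddeev energy if $N=S^2$ and the Skyrme energy if $N=S^3$.

### Previous results

**Closed manifolds.** Let $M$ be closed, connected and oriented, and let $\varphi:M\to S^2\subset\operatorname{Im}\mathbb H$ be smooth. For $q\in W^{1,2}(M,S^3)$ put $\alpha(q)=\langle\bar q\,dq,\varphi\rangle$. Let $\mathcal C_\varphi$ be the set of finite-energy maps $\psi=q\varphi\bar q$ for which $\alpha(q)$ is coclosed and
$$\deg q:=\frac1{2\pi^2}\int_Mq^*\mathrm{vol}_{S^3}\in\{2(\varphi^*\mu_{S^2}\cup\eta)[M]:\eta\in H^1(M;\mathbb Z)\}.$$
This is the Sobolev version of the homotopy class of $\varphi$. The main theorem of Auckly and Kapitanski [1, Theorem 3 and §4] says that $E$ attains its minimum on $\mathcal C_\varphi$. They work with the connection $\bar q\,dq$ and also normalize the harmonic part of $\alpha(q)$. That normalization is achieved by a smooth gauge transformation and does not restrict $\psi$. In [2] they extended the homotopy invariants to all finite-energy maps.

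**Regularity.** Smoothness of minimizers is posed as an open problem in [1]. To my knowledge, regularity has been known only when the minimizer is identified explicitly. The main example is the Hopf map on the round $S^3$ of radius $\rho$. Up to isometries it is the unique minimizer in its class for $\rho\le1$ (Guerra–Lamy–Zemas [9]) and for $\rho\le\sqrt2$ (Wang–Zhang [17]). Manton, Schroers and Singer [15] proved smoothness and multipole expansions for Skyrme solutions whose derivatives are assumed Hölder continuous and decaying. They note that this assumption is not known for minimizers.

For unconstrained maps there is a partial regularity theory for polyconvex integrals, begun by Fusco and Hutchinson [8]; see also [4, 5, 10]. The comparison argument of [8] works in $W^{1,s}$ with $s>\dim M-1$, where restrictions to almost all spheres are continuous. Our problem has the borderline exponent $s=2$ and a manifold constraint.

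**Euclidean space.** For $M=\mathbb R^3$, let $E_k$ be the infimum of $E$ among finite-energy maps of charge $k$. The charge is the Hopf invariant for $S^2$ and the degree for $S^3$. Let $\mathcal S$ be the set of $k\neq0$ for which $E_k$ is attained. In the Faddeev model $\mathcal S$ is infinite and contains $\pm1$ (Lin–Yang [13]). In the Skyrme model $\pm1\in\mathcal S$ [6, 13]. I know of no other specific charge previously shown to lie in $\mathcal S$.

### New results

We always take the representative of $u$ whose value at each point lies in the essential cluster set at that point.

**Theorem A.** *Every minimizer $u$ of the Faddeev energy in any class $\mathcal C_\varphi$ has the following properties.*

*(a) It is $C^\infty$ on an open set of full measure.*

*(b) It is continuous outside a set of Hausdorff dimension at most $1$. More precisely, for $0<\beta<1$ we have $|u(y)-u(x)|=O(\operatorname{dist}(x,y)^\beta)$ as $y\to x$, for all $x$ outside a set of dimension at most $1+2\beta$.*

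Finite energy alone gives nothing of this kind. For example, $(\cos f,\sin f,0)$ has finite energy for every $f\in W^{1,2}(M)$.

We say that $u$ *minimizes in* an open set $O$ if $E(u;O)<\infty$ and $E(u;O)\le E(v;O)$ for every $N$-valued Sobolev map $v$ equal to $u$ outside a compact subset of $O$. A *local minimizer* minimizes in a neighbourhood of each point.

**Theorem B.** *Properties (a) and (b) hold for every local minimizer, for arbitrary $M$ and $N$.*

**Corollary C.** *Let $0<\rho\le\sqrt2$. For every smooth metric on $S^3$ sufficiently $C^1$-close to the round metric of radius $\rho$, all Faddeev minimizers of Hopf invariant one are smooth everywhere.*

**Theorem D.** *The following hold for both the Faddeev and the Skyrme model on $\mathbb R^3$.*

*(i) Every minimizer of given charge satisfies (b) and is smooth outside a compact null set.*

*(ii) Every $k\ne0$ is a sum of pairwise distinct $k_i\in\mathcal S$ with $E_k=\sum E_{k_i}$. In particular, $\mathcal S$ is infinite in the Skyrme model too.*

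*(iii) $\pm2\in\mathcal S$.*

We do not prove that the singular set is always empty, or that every charge is attained on $\mathbb R^3$.

The main new tool is Lemma 2. A $W^{1,2}$ map on a 2-sphere can have long thin spikes, and removing them by linear interpolation creates large minors. We first flatten the spikes onto trees and then retract along the trees. The retraction has rank one, so it costs no quartic energy.

The tree construction adapts ideas of Besicovitch and Gromov from metric geometry. Section 3 follows the blow-up scheme of Evans and of [8], and Section 4 uses De Giorgi's iteration. The use of multipole attraction in Section 6 goes back to Skyrme, Castillejo–Kugler and [15].

## 2. Removing spikes

We use two elementary facts.

**(F1)** If $|\xi'v|\le\lambda|\xi v|$ for all $v$, then $\xi'=L\xi$ with $\|L\|\le\lambda$. Hence $|\xi'v\wedge\xi'v'|\le\lambda^2|\xi v\wedge\xi v'|$. This controls compositions with Lipschitz maps. In particular it applies to the nearest-point projection $\Pi$ onto $N$, which satisfies $\|D\Pi(y)\|\le1+C\operatorname{dist}(y,N)$ near $N$.

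**(F2)** Since $dz^a\wedge dz^b=d(z^adz^b)$, minors converge in distributions under weak $W^{1,2}$ convergence. Also, the integral of $\Lambda^2\nabla z$ over a ball depends only on the trace of $z$.

For a homotopy $H:[0,1]\times S^2\to\mathbb R^m$, write $\dot H=\partial_sH$, and write $dH$ for the derivative along $S^2$. Norms refer to the round metric unless marked otherwise.

**Lemma 1.** *Let $\gamma$ be a smooth metric on $S^2$, and let $w:(S^2,\gamma)\to\mathbb R^m$ be 1-Lipschitz. Let $Z\subset S^2$ be nonempty, compact and path connected, with $\operatorname{Area}_\gamma(S^2\setminus Z)<\tau^2$. Put $D=\operatorname{dist}_\gamma(\cdot,Z)$. Then there is a Lipschitz homotopy $H$ starting at $w$ such that, almost everywhere,*
$$|dH(\xi)|\le C|\xi|_\gamma,\qquad|\dot H|\le CD,\qquad|\dot H\wedge dH(\xi)|\le C\tau|\xi|_\gamma .$$
*Moreover $\operatorname{dist}(H,w(S^2))\le C\tau$ and $\operatorname{dist}(H(1,\cdot),w(Z))\le C\tau$. Here $C=C(m)$.*

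*Proof.* For each $x$ fix a shortest geodesic from $Z$ to $x$. For $0\le t\le D(x)$, let $x[t]$ be the point on it where $D=t$.

*Step 1. If $D(x)=D(y)=t>\tau$ and $x,y$ are joined by a path in $\{D\ge t\}$, then $\operatorname{dist}_\gamma(x,y)\le2\tau$.*

Suppose not. Let $\Psi=(a,b)=(t-D,\operatorname{dist}_\gamma(x,\cdot))$, and form a loop from three arcs:

- the geodesic from $x[0]$ to $x$, on which $b=a$;
- the given path from $x$ to $y$, on which $a\le0$;
- the geodesic from $y$ to $y[0]$, followed by a path in $Z$ to $x[0]$.

On the third arc $a+b\ge2\tau$. On its geodesic part this is the triangle inequality, and on all of $Z$ we have $b\ge a=t$.

Thus $\Psi$ maps the three arcs into the three closed half-planes that lie outside the sides of the open triangle $\Delta=\{a>0,\ b>a,\ a+b<2\tau\}$. A straight-line homotopy within these half-planes deforms the image loop to $\partial\Delta$. Since $S^2$ is simply connected, $\Delta\subset\Psi(S^2)$, and therefore $\Delta\subset\Psi(S^2\setminus Z)$. The Jacobian of $\Psi$ with respect to $\gamma$ is at most $1$, and $|\Delta|=\tau^2$. This contradicts the area hypothesis.

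*Step 2. Flattening.* For $x,y$ in the same component $\Omega$ of $\{D>\tau\}$, define
$$\mu(x,y)=\sup_c\min_cD,\qquad\varrho(x,y)=D(x)+D(y)-2\mu(x,y),$$
where $c$ runs over paths from $x$ to $y$ in $\Omega$. We have
$$\mu(x,z)\ge\min\{\mu(x,y),\mu(y,z)\}\ge\mu(x,y)+\mu(y,z)-D(y),$$
so $\varrho$ is a pseudometric. Applying Step 1 to $x[t]$ and $y[t]$ with $t=\min_cD$ gives $\operatorname{dist}_\gamma\le\varrho+2\tau$. Define $f$ on $\Omega$ by
$$f^i(x)=\inf_{y\in\Omega}\big(w^i(y)+\varrho(x,y)\big).$$
Then $w^i-2\tau\le f^i\le w^i$ and $|f^i(x)-f^i(y)|\le\varrho(x,y)$.

*Step 3. Retraction.* On $[0,1]\times\{D>\tau\}$ put
$$h(s,x)=D(x)-s(D(x)-3\tau)_+,\qquad F(s,x)=f(x[h(s,x)]).$$
Let $c$ be a path in this set from $z_0=(s_0,x_0)$ to $z_1=(s_1,x_1)$. Go along the chosen geodesic from $x_0[h(z_0)]$ to $x_0$, follow the projection of $c$ to $x_1$, and go along the geodesic to $x_1[h(z_1)]$. Along this route $D\ge\min_ch>\tau$. Therefore
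$$|F^i(z_0)-F^i(z_1)|\le h(z_0)+h(z_1)-2\min_ch .$$
Taking short segments for $c$ shows that $F$ is locally Lipschitz. It also shows that, wherever $F$ and $h$ are differentiable, $|\partial_\zeta F^i|\le|\partial_\zeta h|$ for every direction $\zeta$ in $[0,1]\times S^2$. So the full differential of $F$ has rank at most one, and
$$|\dot F^i|\le D,\qquad|dF^i(\xi)|\le|\xi|_\gamma .$$
The same argument gives $|df^i(\xi)|\le|\xi|_\gamma$.

*Step 4. The homotopy.* Let $\chi$ be $0$ on $[0,2\tau]$, $1$ on $[3\tau,\infty)$, and affine in between. Let $H$ be the concatenation of
$$w+s\chi(D)(f-w)\qquad\text{and}\qquad F(s,\cdot)+(1-\chi(D))(w-f),$$
both taken to equal $w$ on $\{D\le2\tau\}$. Since $|\chi'|\,|f-w|\le C$, both satisfy $|dH(\xi)|\le C|\xi|_\gamma$.

In the first part, $|\dot H|\le C\min(\tau,D)$. In the second part, $\dot H=0$ on $\{D\le3\tau\}$ and $H=F$ elsewhere, so $|\dot H|\le CD$ and $\dot H\wedge dH=0$. All values of $H$ lie within $C\tau$ of $w(S^2)$. The final values lie within $C\tau$ of $w(\{D\le3\tau\})$, and hence within $C\tau$ of $w(Z)$. ∎

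**Lemma 2.** *There are $\ell_0>0$ and $C=C(m)$ with the following property. Let $w\in W^{1,2}(S^2,\mathbb R^m)$ take values in a closed set $Y$. Suppose that $k,\kappa,\tau>0$ and $0<\ell\le\ell_0$ satisfy*
$$|\{|w|>k\}|\le2\pi,\qquad\int_{\{|w|>k\}}|dw|\le\kappa\ell,\qquad\ell\,\|\Lambda^2dw\|_{2}\le\tau^2 .$$
*Then there is $H\in W^{1,2}((0,1)\times S^2,\mathbb R^m)$ with $H(0,\cdot)=w$, equal to a fixed map $w_1$ for $s\ge2/3$, such that*
$$|dH|\le C|dw|,\qquad|\Lambda^2dH|\le C|\Lambda^2dw|,\qquad|\dot H\wedge dH|\le C\tau|dw|,$$
$$\|\dot H\|_2\le C\ell\|dw\|_2,\qquad\operatorname{dist}(H,Y)\le C\tau,\qquad|w_1|\le k+\kappa+C\tau .$$

*Proof.* Mollify to obtain smooth maps $w_j\to w$ in $W^{1,2}$ and almost everywhere. The two-dimensional Poincaré inequality on the mollification discs gives $\operatorname{dist}(w_j,Y)\to0$ uniformly.

By the coarea formula and Sard's theorem, for large $j$ there is a regular value $k_j\in(k+\kappa/2,k+\kappa)$ of $|w_j|$ whose level set has length at most $3\ell$. A component of length $l$ lies in a cap of radius $l$, and bounds there an open disc of area at most $\pi l^2$. These discs are nested or have disjoint closures. Let $A_j$ be their union and put $Z_j=S^2\setminus A_j$.

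Then $|A_j|\le9\pi\ell^2$ and $Z_j$ is path connected. The interior of $Z_j$ is connected and misses the level set. Since $|\{|w_j|>k_j\}|\le2\pi+o(1)$, we get $|w_j|\le k_j$ on $Z_j$, provided $\ell_0$ is small.

Let $\gamma_j=w_j^*g_{\rm Eucl}+j^{-2}g_{S^2}$. Then $(\operatorname{tr}\gamma_j)^{1/2}\to|dw|$ in $L^2$, and the area density $J_j$ of $\gamma_j$ converges to $|\Lambda^2dw|$ in $L^1$. Thus
$$\operatorname{Area}_{\gamma_j}(A_j)\le|A_j|^{1/2}\|\Lambda^2dw\|_2+o(1)<(3\tau)^2 .$$
Lemma 1 gives homotopies $H_j$, which we reparametrize to be stationary for $s\ge2/3$. By (F1),
$$|dH_j|\le C(\operatorname{tr}\gamma_j)^{1/2},\qquad|\Lambda^2dH_j|\le CJ_j,\qquad|\dot H_j\wedge dH_j|\le C\tau(\operatorname{tr}\gamma_j)^{1/2}.$$
The distance function $D_j$ vanishes outside $A_j$, so the Sobolev–Poincaré inequality gives
$$\|\dot H_j\|_2\le C\|D_j\|_2\le C\|dD_j\|_1\le C\ell\,\|(\operatorname{tr}\gamma_j)^{1/2}\|_2 .$$
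A subsequence of $H_j$ converges weakly in $W^{1,2}$ and almost everywhere. All the bounds pass to the limit, those on minors by (F2). ∎

We will insert homotopies into thin shells. Let $\frac12\le\rho\le1$, $0<\delta\le\frac14$ and $b>0$. If $W((\rho-\delta s)\theta)=G(s,\theta)$ for $\theta\in S^2$, then
$$\int_{B_\rho\setminus B_{\rho-\delta}}\!\!|\nabla W|^2+b|\Lambda^2\nabla W|^2\le C\delta\!\iint\big(|dG|^2+b|\Lambda^2dG|^2\big)+\frac C\delta\!\iint\big(|\dot G|^2+b|\dot G\wedge dG|^2\big).\tag{1}$$

## 3. Smoothness almost everywhere

In Sections 3 and 4 we work in a chart where $\Gamma^{-1}\le g\le\Gamma$ and $|\nabla g|\le\Gamma$, on coordinate balls of radius at most $1$. Constants may depend on $\Gamma$ and $N$.

Put $\mathbf M(\xi)=(\xi,\Lambda^2\xi)$. The energy is $\int|\mathbf M(\nabla u)|_x^2\,dx$, where the $|\cdot|_x$ are uniformly equivalent inner-product norms that are Lipschitz in $x$. Let $P_{x,r}$ be the mean of $\nabla u$ over $B_r(x)$, and define
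$$X(x,r)=r^{1/2}+\frac1{|B_r|}\int_{B_r(x)}|\mathbf M(\nabla u-P_{x,r})|^2 .$$

**Lemma 3.** *For every $L$ there is $C_L$ such that, for every $\sigma\in(0,\frac14)$, there is $\varepsilon>0$ with the following property. If $u$ minimizes in $B_r(x)$, $|P_{x,r}|\le L$ and $X(x,r)\le\varepsilon$, then*
$$X(x,\sigma r)\le(C_L\sigma^2+\sigma^{1/2})X(x,r).$$

*Proof.* Suppose the conclusion fails for a sequence of metrics, maps $u_j$ and balls $B_{r_j}(x_j)$ with $\lambda_j^2:=X(x_j,r_j)\to0$. Note that $r_j\le\lambda_j^4$. Let $p_j$ and $P_j$ be the means of $u_j$ and $\nabla u_j$, and write
$$u_j(x_j+r_jy)=p_j+r_jP_jy+r_j\lambda_jv_j(y).$$
Then $\int_{B_1}|\nabla v_j|^2+\lambda_j^2|\Lambda^2\nabla v_j|^2\le|B_1|$. Along a subsequence, $P_j\to P$, $|\cdot|_{x_j}\to|\cdot|_*$ and $v_j\rightharpoonup v$ in $W^{1,2}$. Also $\lambda_j\Lambda^2\nabla v_j\rightharpoonup0$ in $L^2$, because it tends to zero in $L^1$.

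We have $\mathbf M(P_j+\lambda_j\xi)=\mathbf M(P_j)+\lambda_j\mathbf M_j(\xi)$, where
$$\mathbf M_j(\xi)=D\mathbf M(P_j)\xi+(0,\lambda_j\Lambda^2\xi).$$
Put $T=D\mathbf M(P)$. Then $|T\xi|\ge|\xi|$ and $\mathbf M_j(\nabla v_j)\rightharpoonup T\nabla v$ in $L^2$. Set $I_j(z)=\int_{B_1}|\mathbf M_j(\nabla z)|_{x_j}^2$.

*Step 1. Comparison.* Suppose that $z_j=v_j$ near $\partial B_1$, that $I_j(z_j)$ is bounded, and that
$$\operatorname{dist}\big(p_j+r_jP_jy+r_j\lambda_jz_j(y),\,N\big)\le Cr_j .\tag{2}$$
Project the map in (2) to $N$ and use it as a competitor. Projecting, and freezing the coefficients at $x_j$, each cost at most a factor $1+Cr_j$. Hence
$$\int_{B_1}|\mathbf M(P_j+\lambda_j\nabla v_j)|_{x_j}^2\le\int_{B_1}|\mathbf M(P_j+\lambda_j\nabla z_j)|_{x_j}^2+Cr_j .$$
Expand the squares. The terms linear in $\mathbf M_j$ cancel by (F2). Since $r_j/\lambda_j^2\to0$,
$$I_j(v_j)\le I_j(z_j)+o(1).\tag{3}$$

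*Step 2. The limit equation.* Take $z_j=v_j+t\phi$ with $\phi\in C_c^\infty(B_1,\mathbb R^m)$. Then $\mathbf M_j(\nabla z_j)-\mathbf M_j(\nabla v_j)\to tT\nabla\phi$ in $L^2$. Letting $j\to\infty$ and then $t\to0^\pm$ in (3) gives
$$\int_{B_1}\langle T\nabla v,T\nabla\phi\rangle_*=0 .$$
This is a strongly elliptic system with constant coefficients. So $v$ is smooth and $\|v\|_{C^2(B_{3/4})}\le C(L)$.

*Step 3. Strong convergence.* Put $w_j=v_j-v$. The integral of $|\nabla w_j|^2+\lambda_j^2|\Lambda^2\nabla w_j|^2$ over $B_{3/4}$ is bounded. By Fatou's lemma and compactness of the trace, there are $\rho\in(\frac12,\frac34)$ and a subsequence such that $f_j(\theta)=w_j(\rho\theta)$ satisfies
$$\|df_j\|_2+\lambda_j\|\Lambda^2df_j\|_2\le C,\qquad\|f_j\|_2\to0 .$$
The map $f_j$ takes values in $Y_j=\{a:\operatorname{dist}(p_j+r_j\lambda_ja,N)\le Cr_j\}$. Since $|f_j|\le1$ somewhere, $\operatorname{dist}(p_j,N)\le Cr_j$.

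We have $\int_{\{|f_j|>1\}}|df_j|\to0$. So Lemma 2 applies to $f_j$ with $k=\kappa=1$, some $\ell_j\to0$, and $\tau_j=\lambda_j^{-1/2}$. Its final map is bounded by $C\tau_j$ and tends to zero in $L^2$. Continue from that map to $0$ by the linear homotopy.

For the combined homotopy and $b=\lambda_j^2$, the first double integral in (1) is bounded. The second tends to zero, because $\ell_j\to0$ and $\lambda_j\tau_j\to0$. Choose $\delta_j\to0$ slowly enough and extend by zero inside the shell. This gives maps $W_j$ on $B_\rho$ with $W_j=w_j$ on $\partial B_\rho$ and
$$\int_{B_\rho}|\nabla W_j|^2+\lambda_j^2|\Lambda^2\nabla W_j|^2\to0 .$$

Let $z_j=v+W_j$ in $B_\rho$ and $z_j=v_j$ outside. The values of $W_j$ lie within $C\tau_j$ of $Y_j\cup\{0\}$, so (2) holds. Also $\mathbf M_j(\nabla z_j)\to T\nabla v$ in $L^2(B_\rho)$. By (3),
$$\limsup_j\int_{B_\rho}|\mathbf M_j(\nabla v_j)|_*^2\le\int_{B_\rho}|T\nabla v|_*^2 .$$
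So the weak convergence is strong. That is, $\nabla v_j\to\nabla v$ and $\lambda_j\Lambda^2\nabla v_j\to0$ in $L^2(B_\rho)$.

*Step 4.* Writing $(\nabla v)_\sigma$ for the mean over $B_\sigma$, we conclude that
$$\frac{X(x_j,\sigma r_j)-(\sigma r_j)^{1/2}}{\lambda_j^2}\to\frac1{|B_\sigma|}\int_{B_\sigma}|\nabla v-(\nabla v)_\sigma|^2\le C'(L)\sigma^2 .$$
This is a contradiction if $C_L>C'(L)$. ∎

**Proposition 4.** *For every $L$ there is $\varepsilon_L>0$ with the following property. If $u$ minimizes in $B_{2r}(x)$, $|P_{x,2r}|\le L$ and $X(x,2r)\le\varepsilon_L$, then $u$ is smooth in $B_r(x)$. Its $C^j$ norms on $B_{r/2}(x)$ are bounded in terms of $j,r,L,N$ and the metric.*

*Proof.* Fix $\sigma$ with $C_{L+1}\sigma^2+\sigma^{1/2}\le\frac12$. For $y\in B_r(x)$ we have $X(y,r)\le C\varepsilon_L$ and $|P_{y,r}|\le L+C\varepsilon_L^{1/2}$. Moreover, $|P_{y,\sigma s}-P_{y,s}|\le\sigma^{-3/2}X(y,s)^{1/2}$. If $\varepsilon_L$ is small, Lemma 3 and induction give
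$$X(y,\sigma^ir)\le2^{-i}X(y,r),\qquad|P_{y,\sigma^ir}|\le L+1\qquad(i\ge0).$$
By Campanato's theorem, $\nabla u$ is Hölder continuous, with uniform bounds.

In a chart of $N$, the Lagrangian is a positive definite quadratic form in $\mathbf M(\nabla u)$ whose coefficients are smooth in $(x,u)$. Since $\mathbf M$ is affine on rank-one lines, the strict Legendre–Hadamard condition holds. Difference quotients and Schauder estimates for the Euler–Lagrange system give the remaining assertions. ∎

We have $|\mathbf M(\xi-P)|\le C(1+|P|)|\mathbf M(\xi)-\mathbf M(P)|$. Hence at every $L^2$ Lebesgue point of $\mathbf M(\nabla u)$, the means $P_{x,r}$ converge and $X(x,r)\to0$. This proves part (a) of Theorem B.

## 4. An oscillation estimate

**Proposition 5.** *For every $t>\frac12$ there is $C_t$ such that, if $u$ minimizes in $B_r(x)$, then*
$$\operatorname*{osc}_{B_{r/2}(x)}u\le C_t\,r\,\big(1+r^{-3}E(u;B_r(x))\big)^t .$$

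*Proof.* *Step 1. A contraction of $N$.* For $p\in N$ and small $k>0$, define on $N$
$$\mu(a)=\min\{1,k/|a-p|\},\qquad R_k(a)=\Pi\big(p+\mu(a)(a-p)\big).$$
The argument of $\Pi$ lies within $\min\{k,(1-\mu)|a-p|\}\le2k(1-\mu)$ of $N$. So $R_k$ stretches tangent vectors by at most $\mu(1+Ck(1-\mu))\le(1+\mu)/2$. It is the identity where $|a-p|\le k$. By (F1), every $N$-valued Sobolev map $V$ satisfies
$$e(V)-e(R_k\circ V)\ge\tfrac12(1-\mu(V))\,e(V).\tag{4}$$

*Step 2. Setting up the iteration.* Let $U(y)=u(x+ry)$, and let $\mathcal E$ be $E/r$ expressed in the variable $y$. Its density is comparable to $|\nabla U|^2+r^{-2}|\Lambda^2\nabla U|^2$. Put $\varepsilon=\mathcal E(U;B_1)$. Let $p\in N$ be a point nearest to the mean of $U$. By the Poincaré and trace inequalities,
$$\int_{B_1}|U-p|^2+\int_{\partial B_\rho}|U-p|^2\le C\varepsilon\qquad(\tfrac12\le\rho\le1).\tag{5}$$

Fix an integer $q\ge3$; constants may now depend on $q$. We claim that there are $c,K_0\in(0,1)$ such that
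$$r\le K\le K_0\ \text{ and }\ \varepsilon\le cK^2(r/K)^{1/(q-2)}\quad\Longrightarrow\quad|U-p|\le2K\ \text{ on }B_{1/2}.\tag{6}$$
Choose $B>1$ with $B^{(q-2)/2}\ge4\cdot8^{(q+1)/2}$. Define
$$\rho_i=\tfrac12+2^{-i-1},\quad k_i=(2-2^{-i})K,\quad\kappa_i=2^{-i-3}K,\quad y_i=c\,(r/K)^{1/(q-2)}B^{-i},$$
$$Y_i=K^{-2}\,\mathcal E\big(U;B_{\rho_i}\cap\{|U-p|>k_i\}\big).$$
Note that $k_{i+1}=k_i+4\kappa_i$ and $Y_0\le y_0$. We assume $Y_i\le y_i$ and prove $Y_{i+1}\le y_{i+1}$. The constants below do not depend on $i,r,K$ or $c$.

*Step 3. A good sphere.* Choose $\rho\in(\rho_{i+1},\rho_i)$ such that $w(\theta)=U(\rho\theta)-p$ satisfies
$$\int_{S^2}|dw|^2+r^{-2}|\Lambda^2dw|^2\le C2^iK^2,\qquad\int_{\{|w|>k_i\}}|dw|^2\le C2^iK^2y_i .$$
By (5), $|\{|w|>k_i\}|\le Cc\le2\pi$ for small $c$. Apply the embedding $W^{1,2}(S^2)\subset L^{4q-2}$ to $(|w|-k_i)_+$. It gives $|\{|w|>k_i+\kappa_i\}|\le C(8^iy_i)^{2q-1}$, and therefore
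$$\kappa_i^{-1}\int_{\{|w|>k_i+\kappa_i\}}|dw|\le C(8^iy_i)^q=:\ell .$$
Put $\delta=(8^i\ell K/r)^{1/2}$ and $\tau=C_12^{-i}r\delta$. For a suitable constant $C_1$ we have $\ell\|\Lambda^2dw\|_2\le\tau^2$. The definitions of $y_i$ and $B$ give
$$\delta\le Cc^{(q-2)/2}4^{-i}y_i,\qquad\ell\le\delta^2,\qquad\tau\le Cr\delta,\qquad\tau\le C\kappa_i\delta .\tag{7}$$

For small $c$, Lemma 2 applies with $k=k_i+\kappa_i$, $\kappa=\kappa_i$ and $Y=N-p$. Let $H$ be the resulting homotopy. By (7), for small $c$ the map $\hat H=\Pi(p+H)$ is well defined, and its final map lies within $k'=k_i+3\kappa_i$ of $p$. So $R=R_{k'}$ fixes that final map.

Let $G$ be $\hat H$ followed by $R\circ\hat H$ run backwards. It is an $N$-valued homotopy from $U(\rho\,\cdot)$ to $R\circ U(\rho\,\cdot)$.

*Step 4. The competitor.* Keep $U$ outside $B_\rho$, insert $G$ in $B_\rho\setminus B_{\rho-\delta}$, and use $R\circ U(\rho y/(\rho-\delta))$ inside. By (1) with $b=r^{-2}$, Lemma 2 and (7), the shell has energy at most
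$$C2^iK^2\big(\delta+\delta^{-1}(\ell^2+r^{-2}\tau^2)\big)\le C2^iK^2\delta .$$
The inner ball has energy at most $(1+C\delta)\mathcal E(R\circ U;B_\rho)$. Minimality gives
$$\mathcal E(U;B_\rho)-\mathcal E(R\circ U;B_\rho)\le C2^iK^2\delta .$$
By (4), the left side is at least $2^{-i-5}K^2Y_{i+1}$. Thus, for small $c$,
$$Y_{i+1}\le C4^i\delta\le Cc^{(q-2)/2}y_i\le y_{i+1}.$$

It follows that $\nabla U=0$ almost everywhere on $B_{1/2}\cap\{|U-p|>2K\}$. So $(|U-p|-2K)_+$ is constant on $B_{1/2}$, and by (5) the constant is zero. This proves (6).

*Step 5.* Choose $q$ with $t\,(2-\frac1{q-2})\ge1$, and put
$$K=r\big(c^{-1}(1+r^{-3}E(u;B_r(x)))\big)^t .$$
If $K\le K_0$, then (6) applies and the oscillation is at most $4K$. Otherwise it is at most $\operatorname{diam}N\le K\operatorname{diam}N/K_0$. ∎

*Proof of Theorem B(b).* Let $1<s<3$. Since $e(u)\in L^1_{\rm loc}$, we have $E(u;B_r(x))=o(r^s)$ for $\mathcal H^s$-almost every $x$. At such points Proposition 5 gives $\operatorname{osc}_{B_r(x)}u=O(r^{1-t(3-s)})$. As $t\downarrow\frac12$ the exponent tends to $(s-1)/2$. So the exceptional set for the exponent $\beta$ is $\mathcal H^s$-null for every $s>1+2\beta$. The set of discontinuities lies in all these exceptional sets, so it has dimension at most $1$. ∎

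## 5. Topological minimizers are local minimizers

### Proof of Theorem A

Let $\omega$ be the area form of $S^2$. Let $\psi=q\varphi\bar q$ have finite energy, with $q\in W^{1,2}(M,S^3)$. Direct computation (compare [1, Lemma 3]) gives
$$d\alpha(q)=\tfrac12(\varphi^*\omega-\psi^*\omega),\qquad\alpha(qe^{\vartheta\varphi})=\alpha(q)+d\vartheta\quad\text{for }\vartheta\in W^{1,2}(M),\tag{8}$$
$$\bar q\,dq=\alpha(q)\varphi+b,\qquad b=\tfrac12\varphi\times(\bar q\,d\psi\,q-d\varphi).$$
The form $b$ takes values in the plane $\varphi^\perp$. Its area form is
$$\Omega(q)=\tfrac14(\psi^*\omega+\varphi^*\omega)+\mathcal L(\bar q\,d\psi\,q),\tag{9}$$
where $\mathcal L$ is linear with smooth coefficients depending only on $\varphi$. Up to a fixed sign, $q^*\mathrm{vol}_{S^3}=\alpha(q)\wedge\Omega(q)$.

If $\alpha(q)$ is coclosed, then (8) gives $\alpha(q)\in W^{1,2}\subset L^6$, so $\Lambda^2dq\in L^{3/2}$. For $W^{1,2}$ maps with minors in $L^{3/2}$, pull-back of smooth 2-forms commutes with $d$ [16]. By the area formula, the signed count of preimages under $q$ is then constant almost everywhere on $S^3$. Hence $\deg q\in\mathbb Z$; see also [2].

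Now let $\psi=q\varphi\bar q$ minimize in $\mathcal C_\varphi$. By Theorem B it suffices to show that $\psi$ is a local minimizer. Suppose not. Then there are $x\in M$, radii $r_j\to0$, and maps $\psi_j$ equal to $\psi$ outside $B_{r_j}(x)$, with $E(\psi_j)<E(\psi)$. Since $E(\psi_j;B_{r_j})\le E(\psi;B_{r_j})\to0$,
$$d\psi_j\to d\psi\quad\text{and}\quad\psi_j^*\omega\to\psi^*\omega\quad\text{in }L^2 .\tag{10}$$
We show that $\psi_j\in\mathcal C_\varphi$ for large $j$, which is a contradiction.

*Lifting.* Every finite-energy map $S^3\to S^2$ has a $W^{1,2}$ lift through the Hopf map [9, Theorem 3.3]. By doubling, the same holds on a ball. Lifting both $\psi_j$ and $\varphi$, we get $q_j'\in W^{1,2}(B_{2r_j},S^3)$ with $\psi_j=q_j'\varphi\bar q_j'$.

On the simply connected shell $B_{2r_j}\setminus\bar B_{r_j}$, the map $\bar q_j'q$ commutes with $\varphi$. So it equals $e^{\theta_j\varphi}$ for some $\theta_j\in W^{1,2}$ [3]. Extend $\theta_j$ to the ball. Define $q_j=q_j'e^{\theta_j\varphi}$ on $B_{2r_j}$ and $q_j=q$ elsewhere. Then $\psi_j=q_j\varphi\bar q_j$ on $M$.

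*Gauge fixing.* The form $\zeta_j=\alpha(q_j)-\alpha(q)$ is supported in $\bar B_{r_j}$. By (8) and (10), $d\zeta_j\to0$ in $L^2$. Its harmonic part also tends to zero. Indeed, for a harmonic 1-form $\eta$, write $*\eta=d\sigma$ near $x$; then $\int\zeta_j\wedge*\eta=\int d\zeta_j\wedge\sigma\to0$.

Choose $\vartheta_j\in W^{1,2}(M)$ so that $\zeta_j+d\vartheta_j$ is coclosed. By the elliptic estimate, $\zeta_j+d\vartheta_j\to0$ in $W^{1,2}$. In particular $d\vartheta_j\to0$ in $L^2_{\rm loc}(M\setminus\{x\})$. After subtracting constants, $\vartheta_j\to0$ in measure.

Put $\tilde q_j=q_je^{\vartheta_j\varphi}$. Then $\alpha(\tilde q_j)$ is coclosed and converges to $\alpha(q)$ in $W^{1,2}$, and $\tilde q_j\to q$ in measure. By (9) and (10), $\Omega(\tilde q_j)\to\Omega(q)$ in $L^2$. Hence $\deg\tilde q_j\to\deg q$. These are integers, so they are eventually equal, and $\psi_j\in\mathcal C_\varphi$. ∎

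### Charges on $\mathbb R^3$ and $S^3$

For a finite-energy map into $S^2$, the field $F(u)=*u^*\omega$ is divergence free and
$$e(u)\ge2|F|+|F|^2\ge2\sqrt2\,|F|^{3/2}.\tag{11}$$
The Hopf invariant is $Q=(16\pi^2)^{-1}\int A\cdot F$, where $\operatorname{curl}A=F$. It is a bounded quadratic form on divergence-free $L^{3/2}$ fields. For maps into $S^3$, the degree is $Q=(2\pi^2)^{-1}\int u^*\mathrm{vol}$, and $|u^*\mathrm{vol}|\le e(u)/6$. In both cases $Q$ is an integer [2, 7]. This gives the following stability property.

**(S)** If $u_j$ and $v_j$ have bounded energies and differ only on sets $A_j$ with $E(u_j;A_j)+E(v_j;A_j)\to0$, then $Q(u_j)=Q(v_j)$ for large $j$.

*Proof of Theorem D(i).* A competitor that lowers the energy in a small ball has small energy there. So by (S), a minimizer of given charge minimizes in all balls of some fixed radius $r_0$, and Theorem B applies. Fix a small $r$. Since $E(u;B_{2r}(x))\to0$ as $|x|\to\infty$, Proposition 4 applies with $L=1$ for all large $|x|$. Thus $u$ is smooth outside a ball, and each of its derivatives is bounded there. ∎

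*Proof of Corollary C.* Let $g_j$ converge in $C^1$ to the round metric, and let $u_j$ be $g_j$-minimizers with $Q=1$. It suffices to find a subsequence of smooth maps.

The $u_j$ form a minimizing sequence for the round metric. By the proof of [1, Theorem 4], a subsequence converges weakly to a minimizer $u$, which is smooth by [9, 17]. Convergence of the energies gives $\mathbf M(du_j)\to\mathbf M(du)$ in $L^2$.

The energy densities are therefore equi-integrable. By (S), the $u_j$ minimize in all balls of a radius independent of $j$. For a suitable $L$ and a fixed small $r$, the hypotheses of Proposition 4 then hold at every point for all large $j$. ∎

## 6. Existence on $\mathbb R^3$

Let $N=S^n$ with $n=2$ or $3$. A finite-energy map satisfies $u-p\in L^6$ for some $p\in S^n$. We rotate so that $p=(1,0,\dots,0)$. By reflection, $E_{-k}=E_k$. We use two known facts.

**Splitting** ([13], [6, Theorem 1]). If $E_k$ is not attained, then $k=k_1+\dots+k_J$ with $J\ge2$, all $k_i\ne0$, and $E_k\ge\sum E_{k_i}$.

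**Energy bounds.** We have
$$E_k>E_1>0\qquad\text{for }|k|\ge2.\tag{12}$$
In the Skyrme model this follows from $E_k\ge12\pi^2|k|$ and $E_1\le12\sqrt2\pi^2$ [6].

In the Faddeev model, the sharp inequality of [17] reads $\|F\|_{3/2}^2\ge2(2\pi^2)^{1/3}|\int A\cdot F|$. Together with (11) it gives $E_k\ge32\sqrt2\pi^2|k|^{3/4}$. The Hopf map composed with inverse stereographic projection has energy $64\pi^2$, and $64<32\sqrt2\cdot2^{3/4}$.

**Lemma 6.** $E_{k+k'}\le E_k+E_{k'}$.

*Proof.* Let $u$ have finite energy. By Hardy's inequality, $e(u)+|u-p|^2/|x|^2$ is integrable. So along some sequence $R\to\infty$, the map $w(\theta)=u(R\theta)-p$ satisfies
$$R\|w\|_{W^{1,2}}^2+R^{-1}\|\Lambda^2dw\|_2^2\to0 .$$
Apply Lemma 2 with both level parameters equal to $\frac18$, with $\ell=R^{-1}$ and $\tau=R^{-1/4}$. Continue linearly to $0$, add $p$, and project to $S^n$. Placed on $R\le|x|\le2R$, this homotopy has energy at most a constant times the displayed quantity.

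By (S), we obtain maps of charge $Q(u)$ that equal $p$ near infinity and have energy $E(u)+o(1)$. When two such maps are placed in disjoint balls, their energies and charges add. ∎

**Lemma 7.** *Let $u=(u_0,u')$ be a minimizer of given charge, and put $v=u'/u_0\in\mathbb R^n$ near infinity. Then either $v\equiv0$ near infinity, or*
$$v=h+O(|x|^{-l-3/2}),\qquad\nabla v=\nabla h+O(|x|^{-l-5/2}),\qquad h=P(x)|x|^{-2l-1},$$
*where $P\ne0$ is an $\mathbb R^n$-valued homogeneous harmonic polynomial of degree $l\ge0$.*

*Proof.* The derivative bounds in the proof of Theorem D(i) and $u-p\in L^6$ show that $v\to0$ at infinity, with all derivatives. The Euler–Lagrange equation says that $\partial_i(A^{ij}\partial_ju)$ is parallel to $u$, where
$$A^{ij}=(1+|\nabla u|^2)\delta^{ij}-\partial_iu\cdot\partial_ju .$$
So each component of $v$ solves $\operatorname{div}(a\nabla v)=0$ with $a=u_0^2A$. The matrix $a-I$ is a smooth function of $(v,\nabla v)$ that vanishes to second order at zero.

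Extend $a$ to a uniformly elliptic matrix on $\mathbb R^3$. Its Green function is comparable to $|x|^{-1}$ [14], so the maximum principle gives $|v|\le C|x|^{-1}$. Schauder estimates on unit balls give $|\nabla v|+|\nabla^2v|\le C|x|^{-1}$, whence $|\nabla a|\le C|x|^{-2}$. Schauder estimates on $B_{|x|/2}(x)$ now give $|\nabla v|\le C|x|^{-2}$. Applied to $v-v(x)$ on $B_1(x)$, they give $|\nabla^2v|\le C|x|^{-2}$. Therefore
$$|a-I|\le C|x|^{-2},\qquad|\nabla a|\le C|x|^{-3}.$$

The Kelvin transform $\tilde v(y)=|y|^{-1}v(y/|y|^2)$ is bounded, and $|\nabla\tilde v|\le C/|y|$. By the last display, its components solve a scalar elliptic equation in a punctured ball, with Lipschitz leading coefficients $I+O(|y|^2)$ and bounded lower-order coefficients. Since $\tilde v\in W^{1,2}$ and a point has zero capacity, the equation holds across $0$. Hence $\tilde v\in W^{2,s}$ near $0$ for every $s<\infty$.

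For such equations, a solution vanishing to infinite order at $0$ vanishes near $0$ [12, Theorem 17.2.6]. A solution of finite vanishing order $l$ equals a nonzero homogeneous harmonic polynomial of degree $l$ plus $O(|y|^{l+1/2})$, with the corresponding gradient estimate [11]. Take the least order among the components and transform back. ∎

**Lemma 8.** *If $k\in\mathcal S$, then some map of charge $2k$ has energy at most $2E_k$.*

*Proof.* Let $u$ attain $E_k$. If $u$ is constant near infinity, take two disjoint copies. Otherwise let $h$ be as in Lemma 7, and put $G=1/(4\pi|x|)$.

For a homogeneous harmonic polynomial $W$ of degree $j$, Maxwell's formula says that $W(\partial)G$ is a nonzero multiple of $W(x)|x|^{-2j-1}$. After rescaling $P$, we may therefore write $h=P(\partial)G$. For $|\nu|=1$ and $O\in SO(n)$, put $h'(x)=Oh(x-\nu)$ and
$$J=\langle-\Delta h,h'\rangle=\langle-\Delta h',h\rangle=(-1)^l\sum_{a,b}O_{ab}\,\big((P_aP_b)(\partial)G\big)(\nu).$$

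*Step 1. We can choose $\nu$ and $O$ with $J>0$.* The polynomial $|x|^2$ is irreducible over $\mathbb C$ and divides no nonzero harmonic polynomial. So a product $W$ of two nonzero complex homogeneous harmonic polynomials has the form $W_0+|x|^2W_1$ with $W_0\neq0$ harmonic. Hence $W(\partial)G=W_0(\partial)G\not\equiv0$ away from $0$.

If $n=2$, apply this to $W=(P_1+iP_2)(P_1-iP_2)$ and take $O=\pm I$. If $n=3$, apply it to $W=P_a^2$ for some $P_a\neq0$. The four diagonal matrices in $SO(3)$ span all diagonal matrices and sum to zero, so one of them gives $J>0$.

*Step 2. Gluing.* Let $0<\eta<\frac14$. Choose $\chi$ equal to $1$ on $B_\eta$, supported in $B_{2\eta}$, with $|\nabla\chi|\le2/\eta$. Put $\chi'=\chi(\cdot-\nu)$ and $v_R(x)=R^{l+1}v(Rx)$. Let $O$ act on $S^n$ by the rotation fixing $p$.

For large $R$, define $u_R(Rx)=u(Rx)$ on $B_\eta(0)$ and $u_R(Rx)=Ou(R(x-\nu))$ on $B_\eta(\nu)$. Elsewhere, let $u_R(Rx)$ be the point near $p$ whose coordinate $u'/u_0$ equals
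$$R^{-l-1}\big[(1-\chi')v_R(x)+(1-\chi)\,Ov_R(x-\nu)\big].$$
In this outer region the energy density is $1+o(1)$ times the Dirichlet density of the coordinate, uniformly as $R\to\infty$. The same is true in the two discarded tails.

Put $\tilde h=(1-\chi')h$ and $\tilde h'=(1-\chi)h'$. Each cutoff acts where the function is smooth, so it changes that function's Dirichlet energy by $O(\eta)$. Lemma 7 and dominated convergence give
$$\lim_{R\to\infty}R^{2l+1}\big(E(u_R)-2E_k\big)=2\int\nabla\tilde h\cdot\nabla\tilde h'+O(\eta).$$

To evaluate the integral, mollify $h$ and $h'$ radially at a scale smaller than $\eta$. By the mean value property, this changes neither the integral nor $J$. Integration by parts then gives
$$\int\nabla\tilde h\cdot\nabla\tilde h'=\int\nabla h\cdot\nabla h'-\int\nabla(\chi'h)\cdot\nabla h'-\int\nabla h\cdot\nabla(\chi h')=J-J-J=-J .$$
Thus $E(u_R)<2E_k$ if we first take $\eta$ small and then $R$ large.

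*Step 3. The charge.* For $n=2$, (11) shows that $F(u_R)-F(u)-F(u)(\cdot-R\nu)\to0$ in $L^{3/2}$. The translates tend weakly to zero, so $Q(u_R)\to2k$. For $n=3$, the same conclusion follows from the corresponding $L^1$ convergence of the degree densities. By integrality, $Q(u_R)=2k$ for large $R$. ∎

*Proof of Theorem D(ii) and (iii).* Apply the splitting property repeatedly. By (12) each nonzero charge costs at least $E_1$, so the process terminates. Together with Lemma 6, it gives
$$k=\sum k_i,\qquad k_i\in\mathcal S,\qquad E_k=\sum E_{k_i}.$$
Choose such a decomposition with the fewest terms. If $k_1=k_2$, then Lemma 6 forces $E_{2k_1}=2E_{k_1}$. Lemma 8 then shows that $2k_1\in\mathcal S$, and merging the two terms gives a shorter decomposition. So the $k_i$ are distinct. A finite set has only finitely many sums of distinct elements, so $\mathcal S$ is infinite. This proves (ii).

Now take $k=2$, and suppose the decomposition has at least two terms. Since they are distinct and sum to $2$, some $|k_i|\ge2$. Then (12) gives $E_2>2E_1$, contradicting Lemma 6. Hence $2\in\mathcal S$, and $-2\in\mathcal S$ by reflection. ∎

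## References

1. D. Auckly, L. Kapitanski, *Analysis of the Faddeev model*, arXiv:math-ph/0403025; published as *Analysis of $S^2$-valued maps and Faddeev's model*, Comm. Math. Phys. 256 (2005).
2. D. Auckly, L. Kapitanski, *The Pontrjagin–Hopf invariants for Sobolev maps*, Commun. Contemp. Math. 12 (2010).
3. F. Bethuel, X. Zheng, *Density of smooth functions between two manifolds in Sobolev spaces*, J. Funct. Anal. 80 (1988).
4. M. Carozza, A. Passarelli di Napoli, *Model problems from nonlinear elasticity: partial regularity results*, ESAIM Control Optim. Calc. Var. 13 (2007).
5. L. Esposito, G. Mingione, *Partial regularity for minimizers of degenerate polyconvex energies*, J. Convex Anal. 8 (2001).
6. M. J. Esteban, *Erratum: Existence of 3D Skyrmions. Complete version*, arXiv:math-ph/0401042.
7. M. J. Esteban, S. Müller, *Sobolev maps with integer degree and applications to Skyrme's problem*, Proc. Roy. Soc. London A 436 (1992).
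8. N. Fusco, J. Hutchinson, *Partial regularity in problems motivated by nonlinear elasticity*, SIAM J. Math. Anal. 22 (1991).
9. A. Guerra, X. Lamy, K. Zemas, *Global minimality of the Hopf map in the Faddeev–Skyrme model with large coupling constant*, Comm. Math. Phys. 407 (2026); arXiv:2507.10686.
10. C. Hamburger, *Partial regularity of minimizers of polyconvex variational integrals*, Calc. Var. Partial Differential Equations 18 (2003).
11. Q. Han, *Singular sets of solutions to elliptic equations*, Indiana Univ. Math. J. 43 (1994).
12. L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
13. F. Lin, Y. Yang, *Existence of energy minimizers as stable knotted solitons in the Faddeev model*, Comm. Math. Phys. 249 (2004); *Energy splitting, substantial inequality, and minimization for the Faddeev and Skyrme models*, Comm. Math. Phys. 269 (2007).
14. W. Littman, G. Stampacchia, H. Weinberger, *Regular points for elliptic equations with discontinuous coefficients*, Ann. Scuola Norm. Sup. Pisa 17 (1963).
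15. N. S. Manton, B. J. Schroers, M. A. Singer, *The interaction energy of well-separated Skyrme solitons*, Comm. Math. Phys. 245 (2004).
16. S. Müller, T. Qi, B. S. Yan, *On a new class of elastic deformations not allowing for cavitation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 11 (1994).
17. G. Wang, M. Zhang, *The sharp curl–Sobolev inequality*, arXiv:2607.23827.
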